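# Stable solutions of the capillary overdetermined problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the overdetermined problem
$$\operatorname{div}\Big(\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\Big)+f(u)=0\ \text{ in }\Omega\subset\mathbb R^n,\qquad u=0,\quad|\nabla u|=\kappa\ \text{ on }\partial\Omega,$$
and its semilinear counterpart, for a class of functions $f$ containing the classical capillary and Allen–Cahn nonlinearities. Our main theorem states that if $n=3$ and $u$ is stable, then $\Omega$ is a half-space and $u$ is parallel. Nothing is assumed about the topology of $\Omega$, the monotonicity of $u$, or the growth of the energy. We also treat solutions that are stable outside a compact set. In every dimension, $\Omega$ is then a ball or the complement of a ball, unless $\kappa$ is the boundary slope of the parallel solution. In that remaining case, for $n=3$, the boundary has finite total curvature and finite topology.

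## 1. Introduction and statement of the main results

A wetting liquid climbs along a vertical wall. If the wall stands over $\partial\Omega$, the height $h$ of the liquid satisfies $\operatorname{div}(\nabla h/\sqrt{1+|\nabla h|^2})=bh$ with $b>0$, and its graph meets the wall at an angle $\theta\in(0,\pi/2)$. Suppose that the contact line is horizontal, at height $c_h>0$. Then $u=c_h-h$ solves the *classical capillary overdetermined problem*
$$\operatorname{div}\Big(\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\Big)+b(c_h-u)=0\ \text{ in }\Omega,\qquad u=0,\quad |\nabla u|=\cot\theta\ \text{ on }\partial\Omega.\tag{1.1}$$
The same system describes a puddle resting on a horizontal plane. Serrin [Se] proved that a bounded $\Omega$ must be a ball, and Reichel [Re] and Sirakov [Si] treated exterior domains. Lian and Sicbaldi [LS] proved that a planar $\Omega$ with unbounded connected boundary must be a half-plane.

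We consider the more general problem
$$\begin{cases}\operatorname{div}V(\nabla u)+f(u)=0&\text{in }\Omega,\\ 0<u<L&\text{in }\Omega,\\ u=0,\quad|\nabla u|=\kappa>0&\text{on }\partial\Omega,\end{cases}\tag{1.2}$$
where $V(p)=\Phi'(|p|)\,p/|p|$ and either $\Phi(t)=\sqrt{1+t^2}-1$ or $\Phi(t)=t^2/2$. Throughout, $\Omega\ne\mathbb R^n$ is a smooth connected open set, $u$ is smooth up to the boundary, and $f$ is a smooth function with
$$f(L)=0,\qquad f(t)\ge c_0\,t(L-t)\quad\text{on }[0,L],\qquad c_0>0.\tag{1.3}$$
This covers $f(t)=b(c_h-t)$ and $f(t)=t-t^3$. The solution is *parallel* if it is a function of one Cartesian coordinate. Put
$$W(t)=\int_t^Lf,\qquad E(t)=t\Phi'(t)-\Phi(t).$$
A parallel solution in a half-space exists exactly when $E(\kappa)=W(0)$. We then call $\kappa$ *critical*. For (1.1) this means $bc_h^2=2(1-\sin\theta)$.

Berestycki, Caffarelli and Nirenberg [BCN] conjectured, for the Laplacian, that a domain with connected complement carrying a bounded solution is a ball, a half-space, a cylinder, or the complement of one of these. Ros, Ruiz and Sicbaldi [RRS] proved this in the plane when $\partial\Omega$ is unbounded. In $\mathbb R^3$ it fails: del Pino, Pacard and Wei [DPW] built solutions modelled on catenoids and Delaunay surfaces. Rigidity in higher dimensions has therefore been obtained under geometric or monotonicity hypotheses, see [FV, WW1], and [CFMMR] for capillary graphs.

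For minimal surfaces in $\mathbb R^3$, stability alone forces flatness [dCP, FCS, Po], and finite index forces finite total curvature [FC]. The analogy between the two theories suggests the following.

**Question.** Is the half-space the only domain of $\mathbb R^3$ that carries a stable solution of (1.2)?

Let $\nu$ be the *inner* unit normal of $S=\partial\Omega$. Let $A$ be its second fundamental form, $H=\operatorname{div}_S\nu$ its mean curvature, and $a=DV(\nabla u)$. The second variation of the energy, with the boundary free to move, is
$$Q(\varphi)=\int_\Omega\big(a(\nabla\varphi,\nabla\varphi)-f'(u)\varphi^2\big)-\frac1\kappa\int_S\big(f(0)+\Phi'(\kappa)H\big)\varphi^2 .$$
We call $u$ *stable* if $Q(\varphi)\ge0$ for every Lipschitz $\varphi$ with compact support in $\overline\Omega$. For (1.1) this is the stability of the puddle. We call $u$ *stable outside a compact set* if $Q(\varphi)\geq 0$ whenever $\varphi$ also vanishes on a fixed ball. Solutions of finite Morse index have this property.

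Our main result answers the question.

**Theorem 1.1.** *Let $n=3$ and let $u$ be a stable solution of (1.2) with bounded gradient. Then $\Omega$ is a half-space and $u$ is parallel.*

For noncritical $\kappa$ we obtain a classification in every dimension.

**Theorem 1.2.** *Let $n\ge2$, let $\kappa$ be noncritical, and let $u$ be a solution of (1.2) with bounded gradient. Then $u$ is not stable. If $u$ is stable outside a compact set, then $\Omega$ is a ball or the complement of a ball.*

In the critical case we prove the analogue of Fischer-Colbrie's theorem.

**Theorem 1.3.** *Let $n=3$, let $\kappa$ be critical, and let $u$ be a solution of (1.2) with bounded gradient that is stable outside a compact set. Then*
$$\int_{\partial\Omega}\big(|A|^2+|H|\big)<\infty .$$
*Moreover, $\partial\Omega$ has finitely many components. Each has at most quadratic intrinsic area growth and is conformally a compact surface with finitely many punctures.*

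For the classical problem no bound on $u$ or $\nabla u$ has to be assumed.

**Corollary 1.4.** *The conclusions of Theorems 1.1–1.3 hold for all solutions of (1.1) with the corresponding stability property. In particular, the only stable solution of (1.1) in $\mathbb R^3$ is the meniscus of a planar wall.*

**Remark 1.5.** The gradient is automatically bounded for the Laplacian [RSW, Lemma 2.2], and for the mean curvature operator when $f'\le0$ [LS, Theorem 1.5]. Some restriction on the dimension is necessary in Theorem 1.1, because the monotone solutions of [DPW] in $\mathbb R^n$, $n\ge9$, are stable. We do not settle the critical case for $4\le n\le8$.

The closest earlier result is due to Chan, Fernández-Real, Figalli and Serra [CFFS]. They classified the stable solutions in $\mathbb R^3$ of two free boundary problems for harmonic functions: the Bernoulli problem and the Allen–Cahn problem with step potential. For the Allen–Cahn equation in the whole space, stable solutions were classified in $\mathbb R^3$ in [LLWWWW, CFFFS] and up to $\mathbb R^7$ in the preprint [OA]. Finite index solutions in $\mathbb R^3$ are studied in [LWWW] for that equation and in [FFS] for the Bernoulli problem. These results do not apply to (1.2), which has both a free boundary and an infinite tail through which distant pieces of the boundary interact.

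From [CFFS] we take the general plan: isolate the points where $u$ is far from parallel, and control the rest by Pogorelov's argument [Po]. The attraction between neighbouring sheets is familiar from [WW2, CM], where it is described by a Toda system. Our main new tool avoids such a reduction. It is the inequality
$$\int_S(|A|^2+cH)\,\psi^2\le2\int_S|\nabla\psi|^2 ,$$
which holds with no error term on the part of $S$ where $u$ is almost parallel, whatever the neighbouring sheets look like. We prove it on an immersed normal tube, using the Modica type estimate of [LS, RSW].

**Organization of the paper.** Section 2 contains the proof of Theorem 1.2. In Section 3 we bound the curvature of $\partial\Omega$. Section 4 proves the inequality above, and Section 5 draws its geometric consequences. The remaining results are proved in Section 6.

## 2. The stability inequality and proof of Theorem 1.2

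Write $q=|\nabla u|$, and $N=\nabla u/q$ where $q>0$. Since $q$ is bounded, $a$ is uniformly elliptic. We write $X\lesssim Y$ for $X\le CY$.

From now on $u$ is stable outside a ball $B_{k_0}$. We fix a smooth $\zeta_0$ with $0\le\zeta_0\le1$ that vanishes on $B_{k_0}$ and equals $1$ outside a larger ball. The symbol $C_*$ denotes constants produced by this cut-off. **If $u$ is stable, we take $\zeta_0\equiv1$ and $C_*=0$.**

For Lipschitz $\zeta$ with compact support, the equation gives
$$\Phi'(\kappa)\int_S\zeta=\int_\Omega\big(f(u)\zeta-V(\nabla u)\cdot\nabla\zeta\big).\tag{2.1}$$
In particular $|S\cap B_r(x)|\lesssim r^n$ for $r\ge1$.

The case $\omega=0$ of the next lemma is the Sternberg–Zumbrun inequality [SZ].

**Lemma 2.1.** *Let $\omega$ be Lipschitz and vanish on $S$. Put $q_\omega=(q^2+\omega^2)^{1/2}$ and $N_\omega=(\nabla u,\omega)/q_\omega$. For Lipschitz $\zeta$ with compact support, vanishing on $B_{k_0}$,*
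$$c\int_{\{q_\omega>0\}} q_\omega^2|\nabla N_\omega|^2\zeta^2\le C\int_\Omega q^2|\nabla\zeta|^2+Q(\omega\zeta).$$

*Proof.* On $S$ we have $\nabla u=\kappa\nu$ and $D^2u\,\nu=u_{\nu\nu}\nu$, and the equation reads
$$\Phi''(\kappa)u_{\nu\nu}+\Phi'(\kappa)H+f(0)=0.\tag{2.2}$$
So each derivative $u_i$ solves the linearized equation with the Robin condition of $Q$. Hence $Q(u_i\zeta)=\int u_i^2a(\nabla\zeta,\nabla\zeta)$. Splitting $(\nabla u,\omega)\zeta$ into modulus and direction gives
$$\sum_iQ(u_i\zeta)+Q(\omega\zeta)=Q(q_\omega\zeta)+\int q_\omega^2\zeta^2\sum_ja(\nabla N_\omega^j,\nabla N_\omega^j),$$
and $Q(q_\omega\zeta)\ge0$. ∎

Define $P=W(u)-E(q)+E(\kappa)-W(0)$, which vanishes on $S$. In a frame with $e_n=N$ we have $q^2|\nabla N|^2=\sum_{i<n}\sum_ju_{ij}^2$. Using the equation to express $u_{nn}$, we find
$$|D^2u|\lesssim q|\nabla N|+f(u),\qquad|\nabla P|\lesssim q^2|\nabla N|.\tag{2.3}$$
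The left-hand sides vanish almost everywhere on $\{q=0\}$.

**Proof of Theorem 1.2.** For small $\varepsilon>0$ let $\eta=\zeta_0\exp(-\varepsilon\sqrt{1+|x|^2})$, and put
$$\mathcal S=\int_S\eta^2,\qquad\mathcal M=\int_\Omega\big(q^2+(L-u)^2\big)\eta^2 .$$
Both are finite, and $\eta$ is an admissible test function by approximation. Lemma 2.1 gives
$$\int q^2|\nabla N|^2\eta^2\lesssim\varepsilon^2\mathcal M+C_*.\tag{2.4}$$

**Step 1: $\mathcal M\lesssim\mathcal S+C_*$.** Taking $\zeta=(L-u)\eta^2$ in (2.1) gives
$$\mathcal M_0:=\int\big(q^2+f(u)(L-u)\big)\eta^2\lesssim\mathcal S+\varepsilon\mathcal M+C_*.$$
If $f(0)>0$, then $\mathcal M\lesssim\mathcal M_0$ and we are done.

Otherwise $f'\ge c>0$ on some interval $[0,2c_1]$. Let $\theta_0(u,q)$ be a cut-off equal to $1$ on $\{u\le c_1,\ q\le\kappa/4\}$ and supported in $\{u\le2c_1,\ q\le\kappa/2\}$. It vanishes on $S$. From $Q(\theta_0\eta)\ge0$, (2.3) and (2.4) we get
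$$\int\theta_0^2\eta^2\lesssim\int(q^2+|D^2u|^2)\eta^2+C_*\lesssim\mathcal M_0+\varepsilon^2\mathcal M+C_*.$$
Where $\theta_0\neq1$ we have $(L-u)^2\lesssim q^2+f(u)(L-u)$. Thus $\mathcal M\lesssim\mathcal M_0+\varepsilon^2\mathcal M+C_*$, and the claim follows for small $\varepsilon$.

**Step 2: an upper bound for $\mathcal S$.** As a function of $(u,q)$, $P$ equals $E(\kappa)\ne0$ at $(0,0)$. It equals $E(\kappa)-W(0)\neq0$ at $(L,0)$, since $\kappa$ is noncritical. So there are $c_2>0$ and a cut-off $\chi$ with $\chi(0)=1$ such that, on the support of $\chi(P)$,
$$q\ge c_2\quad\text{or}\quad c_2\le u\le L-c_2 .$$
In particular $1\lesssim q^2+(L-u)^2$ there.

Choose $\theta_1\in C_c^\infty(0,L)$ equal to $1$ near $[c_2,L-c_2]$. Let $\omega=\gamma\theta_1(u)$, where $\varepsilon\le\gamma<\min(1,c_2^2)$. Then $Q(\omega\eta)\lesssim\gamma^2\mathcal M+C_*$, and Lemma 2.1 gives
$$\int q_\omega^2|\nabla N_\omega|^2\eta^2\lesssim\gamma^2\mathcal M+C_*.\tag{2.5}$$
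We claim that, on the support of $\chi(P)$,
$$|\nabla N_\omega|\lesssim\gamma^{1/2}+\gamma^{-3/2}q_\omega^2|\nabla N_\omega|^2.\tag{2.6}$$
Where $q\ge\sqrt\gamma$ this is Young's inequality. Where $q<\sqrt\gamma$ we have $\omega=\gamma$ locally and $|D^2u|\gtrsim f(u)\gtrsim1$. Therefore
$$q_\omega^2|\nabla N_\omega|^2=|D^2u|^2-|\nabla q_\omega|^2\ge\gamma^2q_\omega^{-2}|D^2u|^2 .$$
This gives $q_\omega^2|\nabla N_\omega|\gtrsim\gamma$, and (2.6) follows.

The field $\chi(P)\nabla u/q_\omega$ equals $\nu$ on $S$. The divergence theorem and (2.3)–(2.6) give
$$\mathcal S\lesssim\int\big(\chi(P)|\nabla N_\omega|+|\nabla P|\big)\eta^2+\varepsilon\mathcal M+C_*\lesssim\gamma^{1/2}\mathcal M+\gamma^{-3/2}C_* .$$

**Step 3: conclusion.** Fix $\gamma$ small. Steps 1 and 2 give $\mathcal M\le C_*$ uniformly in $\varepsilon$. This is impossible if $u$ is stable. In general it shows that $\int_\Omega(L-u)^2<\infty$.

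For $y\in S$ let $v(r)=|\Omega\cap B_r(y)|$. By (2.1) and the isoperimetric inequality, $v^{(n-1)/n}\lesssim v+v'$. Hence $v(r)\gtrsim r^n$ for small $r$, uniformly in $y$. Since $u$ is Lipschitz, a fixed ball around each point of $S$ contributes a fixed amount to $\int(L-u)^2$. So $S$ is compact.

If $\Omega$ is bounded, it is a ball by [Se]. Otherwise $L-u$ is a positive solution in an exterior domain, with constant Cauchy data, tending to $0$ at infinity. Its nonlinearity is nonincreasing near $0$. By [Re, Si], such a domain is the complement of a ball. ∎

## 3. Boundedness of the curvature

In Sections 3–5 we assume that $n=3$ and that $\kappa$ is critical. We use two known results.

**Theorem A** ([LS, Theorems 1.7 and 2.1], [RSW, Theorems 1.1 and 1.2]). *We have $E(q)\le W(u)$ in $\Omega$. Moreover, either $H>0$ on $S$, or $\Omega$ is a half-space and $u$ is parallel.*

Those papers use the primitive $F=-W$ and the opposite sign for $H$.

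**Theorem B.**

(i) ([CFFS, Theorem 1.5]) *A classical stable solution of the one-phase Bernoulli problem in $\mathbb R^3$ has zero Hessian in its positivity set.*

(ii) ([WZ, Corollary 1.9]) *For every contact angle, a complete, properly embedded, two-sided, stable capillary minimal hypersurface $M^3\subset\mathbb R^4_+$ with $|M\cap B_r|\le Cr^3$ is flat.*

Consider a stable solution with $f\equiv0$ and bounded gradient in a smooth domain of $\mathbb R^3$. For the Laplacian it is affine by (i). For the mean curvature operator, its graph satisfies the hypotheses of (ii), because $Q(\varphi)$ is the capillary second variation for the normal speed $\varphi/\sqrt{1+q^2}$. So it is affine in this case too.

**Proposition 3.1.** *All derivatives of $u$ are bounded in $\overline\Omega$. In particular $|A|+|\nabla A|\le C$.*

*Proof.* A local bound on $D^2u$ bounds $A$. It also gives $u(y+t\nu)\ge\kappa t-Ct^2$, so each sheet of $S$ has a collar of definite width in $\Omega$. The partial hodograph transform and the estimates for oblique problems [KN, Li] then bound all higher derivatives. So it suffices to bound $D^2u$.

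Suppose that $D^2u$ is unbounded. By point selection there are $x_k\to\infty$ with $M_k=|D^2u(x_k)|\to\infty$ and $|D^2u|\le2M_k$ in $\Omega\cap B_{k/M_k}(x_k)$. Consider the functions $M_ku(x_k+x/M_k)$.

If their boundaries escape to infinity, then after subtracting constants they converge to an entire solution of $\operatorname{div}V(\nabla v)=0$ with bounded gradient and $|D^2v(0)|=1$. This contradicts the Liouville theorem for the derivatives of $v$.

Otherwise we obtain a non-affine solution $v>0$ with $f\equiv0$, with bounded gradient and Hessian, in a connected open set $\Omega_\infty$. The boundary consists of smooth sheets, on which $v=0$ and $|\nabla v|=\kappa$. Two sheets might touch, with opposite normals. We now exclude this.

In the rest of this proof, $q$, $N$ and $a$ refer to $v$. Let $\mathcal L=\operatorname{div}(a\nabla\,\cdot)$. Where $q>0$ we have $\mathcal Lq=q\sum_ja(\nabla N^j,\nabla N^j)\ge0$. Where $q\ge\kappa$ we have $|\mathcal Lv|\lesssim|\nabla q|$.

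Suppose that $z=q-\varepsilon\log(1+v)$ has supremum larger than $\kappa$. Along a maximizing sequence, $v$ is bounded and the distance to the boundary is bounded below. Passing to a limit of translates, we may assume that $z$ has an interior maximum. At that point $|\nabla q|=\varepsilon q/(1+v)$, so
$$\mathcal Lz\ge\varepsilon(1+v)^{-2}(c-C\varepsilon)>0$$
for small $\varepsilon$, which is impossible. Hence $q\le\kappa$.

Since $v$ is not affine, $q\not\equiv\kappa$. Hopf's lemma and (2.2) then give $H>0$ on every sheet. At a contact point the two mean curvatures would have nonpositive sum. So $\Omega_\infty$ is a smooth domain. Stability passes to the limit, and this contradicts Theorem B. ∎

**Lemma 3.2.** *We have $q(x)\le Ce^{-c\operatorname{dist}(x,S)}$.*

*Proof.* We argue as in [BCN]. Let $\overline{B_R(x_0)}\subset\Omega$ and $w=(1-|x-x_0|^2/R^2)^2$. Then $a_{ij}w_{ij}\ge-CR^{-2}w$.

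Raise the multiples $\tau w$, starting from $\tau=0$, until they touch $u$ from below. At the contact point $f(u)\le CR^{-2}u$, so (1.3) gives $u\ge L-CR^{-2}$ there. Hence $u(x_0)\ge\tau\ge L-CR^{-2}$.

Far from $S$ we therefore have $a_{ij}(L-u)_{ij}\ge c(L-u)$. Comparison with multiples of $\sum_i\cosh(c'(x-x_0)_i)$ shows that $L-u$ decays exponentially. Interior estimates give the same decay for $q$. ∎

## 4. A stability inequality on the boundary

Let $g:[0,\infty)\to[0,L)$ be the parallel profile, so that $g(0)=0$ and $E(g')=W(g)$. Put
$$\rho=g',\qquad m=\rho\,\Phi'(\rho),\qquad\mu=-\rho'/\rho,\qquad\lambda=\sqrt{-f'(L)}>0 .$$
The equation for $g$ is $f(g)=\mu\rho\Phi''(\rho)$. Both $\rho$ and $f(g)$ are smooth functions of $L-g$ with a simple zero. Hence
$$\rho(t)\asymp e^{-\lambda t},\qquad\mu=\lambda+O(\rho),\qquad\mu'=O(\rho).$$
Differentiation gives
$$m'=-\mu m-\rho f,\qquad f'\rho^2+\mu^2\rho^2(\Phi''+\rho\Phi''')=\mu'\rho^2\Phi''.\tag{4.1}$$

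Let $d=g^{-1}(u)$. Theorem A says that $|\nabla d|\le1$ and $H\geq0$. As long as the normal ray from $y\in S$ stays in $\Omega$, define
$$s(y,t)=t-d\big(y+t\nu(y)\big).$$
This function is nonnegative and nondecreasing in $t$.

**Definition.** A point $y\in S$ is *$\delta$-good* if $|A(y)|<\delta$, the segment $y+(0,1/\delta]\,\nu(y)$ lies in $\Omega$, and $s(y,1/\delta)<\delta$.

The $\delta$-good points form an open set. We denote by $d_\Omega$ the length distance in $\overline\Omega$.

**Lemma 4.1.** *For every $\delta>0$ there are $R_0\geq1$ and $c_\delta>0$ such that every $y\in S$ that is not $\delta$-good satisfies*
$$\int_{\{d_\Omega(\cdot,y)<R_0\}}q^2|\nabla N|^2\ge c_\delta .$$

*Proof.* Otherwise there are points $y_k$, not $\delta$-good, for which the integral over the ball of radius $k$ tends to $0$. Normalize so that $y_k=0$ and $\nu(y_k)=e_3$. By Proposition 3.1, a subsequence of the solutions converges to some $u_\infty$. The convergence is smooth on the collar of the sheet through $0$ and wherever $u_\infty>0$.

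Let $U$ be the component of $\{u_\infty>0,\ \nabla u_\infty\ne0\}$ containing this collar. Then $N\equiv e_3$ in $U$, so the limit sheet is $\{x_3=0\}$. On any slab $\{0<x_3<t\}\subset U$ we have $u_\infty=g(x_3)$. Since $g(t)>0$, $g'(t)>0$ and $D^2u_\infty$ is bounded, $U$ then contains a thicker slab. So $u_\infty=g(x_3)$ for all $x_3>0$. Hence $y_k$ is $\delta$-good for large $k$, a contradiction. ∎

**Proposition 4.2.** *There are $\delta,c>0$ and a bounded set, empty if $u$ is stable, with the following property. If $\psi$ is Lipschitz on $S$, with compact support consisting of $\delta$-good points outside that set, then*
$$\int_S(|A|^2+cH)\psi^2\le2\int_S|\nabla\psi|^2.\tag{4.2}$$

*Proof.* We first choose $s_0$ small and $\Lambda$ large, and then $\delta$ small. Constants do not depend on these three parameters unless indicated. We write $o(1)$ for quantities that tend to $0$ as $\delta\to0$ with $s_0,\Lambda$ fixed. We write $\epsilon$ for quantities bounded by $C(s_0^{1/2}+e^{-\lambda\Lambda/4})+o(1)$.

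Let $K$ be the Gauss curvature of $S$, and put
$$\mathcal G=\int_S\big(|\nabla\psi|^2+(|A|^2+H)\psi^2\big),\qquad\sigma=\int_0^\infty m\,dt,\qquad\sigma_1=\int_0^\infty t\,m\,dt,\qquad I=\sigma H+2\sigma_1K .$$

**Step 1: the immersed tube.** Let $\mathcal T$ be the set of pairs $(y,t)$ such that $y$ is $\delta$-good, $t\ge0$, $t^2|A(y)|<1$ and $y+(0,t]\nu(y)\subset\Omega$. The map $(y,t)\mapsto y+t\nu(y)$ is a local diffeomorphism from $\mathcal T$ to $\overline\Omega$. We pull back the Euclidean metric and $u$, and we write $\nu=\nabla t$.

The metric is the product metric up to a factor $1+O(\delta^{1/2})$. With $H_t=\operatorname{div}\nu$, we have exactly
$$H_t\,d\mathrm{vol}=(H+2tK)\,dt\,dS .$$
From now on $\rho,m,\mu$ are evaluated at $d=t-s$. Thus
$$\nabla u=\rho(\nu-\nabla s),\qquad|\nabla s|^2\le2\partial_ts\le4,\qquad s=|\nabla s|=0\ \text{ at }t=0 .$$

Let $\vartheta=\vartheta_0(t^2|A(y)|)$, where the cut-off $\vartheta_0$ equals $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. Put $\Psi=\psi\vartheta$. All our test functions will be multiples of $\Psi$ supported in $\{s\le\Lambda+2\}$.

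On that set $\rho\le C_\Lambda e^{-\lambda t}$, and $d\ge1$ when $t\ge1/\delta$. So it stays away from the points where a ray leaves $\Omega$. Its intersection with $\operatorname{supp}\Psi\cap\{t\le T\}$ is compact in $\mathcal T$ for each $T$. The exponential decay allows us to integrate by parts.

The form $Q_{\mathcal T}$, defined on $\mathcal T$ by the same formula as $Q$, is nonnegative on these functions. Indeed, truncate $\varphi$ at large $t$, and let $\bar\varphi(x)^2$ be the sum of $\varphi^2$ over the preimages of $x$. By the Cauchy–Schwarz inequality, $Q(\bar\varphi)\le Q_{\mathcal T}(\varphi)$. If a point of the support is mapped into $B_{k_0}$, then $t\le\sup_{B_{k_0}\cap\Omega}d+\Lambda+2$, so $y$ lies in a bounded set. This is the set excluded in the statement.

We record three facts, valid on $\{s\le\Lambda+2\}$ and uniformly in $y$.

(a) If $s>s_0$, then $t>1/\delta$. On that region $\rho=o(1)$ and $\int\rho^2\,dt=o(1)$.

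(b) On the support of $\nabla\vartheta$ we have $t\ge\frac12|A|^{-1/2}$ and, by Proposition 3.1, $|\nabla\vartheta|\lesssim1+t^2$. Hence $\int\rho^2|\nabla\vartheta|^2dt=o(1)|A|^2$.

(c) We have $s<\delta$ for $t\le1/\delta$, and $\int_0^{1/\delta}|\nabla s|^2dt\le2\delta$. So, in integrals with weight $(1+t)\rho^2$, replacing $d$ by $t$ and the cut-offs by $1$ produces an error $o(1)$.

**Step 2: the equation for $s$.** Define
$$Z=\rho\,\big[V(\rho\nu)-V(\nabla u)\big].$$
It vanishes at $t=0$. Taylor's formula gives
$$Z\cdot\nabla s\gtrsim\rho^2|\nabla s|^2,\qquad Z=\rho^2\nabla s+O(\rho^3|\nabla s|),\qquad Z\cdot\nu=\rho^2\Phi''(\rho)\,\partial_ts+O(\rho^3|\nabla s|^2).$$
We have $\rho V(\rho\nu)=m\nu$ and $\operatorname{div}V(\nabla u)=-f$. Using (4.1), we obtain
$$\operatorname{div}Z=mH_t-\mu Z\cdot(\nu-\nabla s)+\rho f\,\partial_ts .$$
Since $f=\mu\rho\Phi''$, the terms linear in $\partial_ts$ cancel, and
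$$\operatorname{div}Z=mH_t+\lambda\rho^2|\nabla s|^2+O(\rho^3|\nabla s|^2).\tag{4.3}$$

**Step 3: an energy estimate.** Let $\beta$ be the continuous function given by
$$\beta(s)=1-\frac{s}{2s_0}\ \text{ on }[0,s_0],\qquad\beta(s)=c_\beta\big(e^{-3\lambda s/2}-e^{-3\lambda(\Lambda+2)/2}\big)_+\ \text{ for }s\ge s_0 .$$
Here $c_\beta\asymp1$. Put $\mathcal E=\int_{\mathcal T}|\beta'(s)|\rho^2|\nabla s|^2\Psi^2$. Testing (4.3) with $\beta(s)\Psi^2$ gives
$$\int\Psi^2\Big(|\beta'|\,Z\cdot\nabla s-\beta\big(\lambda+O(\rho)\big)\rho^2|\nabla s|^2\Big)=\int mH_t\beta\Psi^2+2\int\beta\Psi Z\cdot\nabla\Psi .$$

The left-hand side is at least $c\,\mathcal E$. For $s\le s_0$ this holds because $|\beta'|=1/(2s_0)$ is large. For $s>s_0$ it holds because $|\beta'|\ge\frac32\lambda\beta$ and $\rho=o(1)$.

By (c) and $H\ge0$, the first term on the right is $\int_SI\psi^2+o(1)\mathcal G$. Next, $\beta^2/|\beta'|$ is at most $2s_0$ for $s\le s_0$, and it is bounded for $s_0<s<\Lambda+2$. By (a) and (b), the second term is therefore at most $C\mathcal E^{1/2}\big((s_0+o(1))\mathcal G\big)^{1/2}$. Thus
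$$c\,\mathcal E\le\int_SI\psi^2+\epsilon\,\mathcal G.\tag{4.4}$$

**Step 4: the second variation.** Let $\chi(s)=\min\{1,(\Lambda+1-s)_+\}$. We test with $\varphi=\rho\xi$, where
$$\xi=e^{-\lambda s}\chi(s)\Psi,\qquad G:=\nabla\xi+\lambda\xi\nabla s=e^{-\lambda s}\nabla(\chi\Psi).$$
Put $Y=\mu\rho^2\Phi''(q)\nabla d$. Since $a\nabla d=\Phi''(q)\nabla d$,
$$Q_{\mathcal T}(\varphi)=\int\Big(\rho^2a(\nabla\xi,\nabla\xi)-Y\cdot\nabla\xi^2+(\mu Y\cdot\nabla d-f'\rho^2)\xi^2\Big)-\int_S\big(\kappa f(0)+m(0)H\big)\psi^2 .$$
Write $Y=f\rho\,\nu-Y_1$. By Taylor's formula,
$$Y_1=\lambda\rho^2\nabla s+O(\rho^3|\nabla s|),\qquad Y_1\cdot\nu=\mu\rho^2(\Phi''+\rho\Phi''')\,\partial_ts+O(\rho^3|\nabla s|^2).$$

Integrate the term $-f\rho\,\nu\cdot\nabla\xi^2$ by parts. Its boundary contribution cancels $\kappa f(0)\int_S\psi^2$, and
$$\operatorname{div}(f\rho\,\nu)=f\rho H_t+(f'\rho^2-\mu f\rho)(1-\partial_ts).$$
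The total coefficient of $\xi^2$ becomes
$$f\rho H_t-\big[f'\rho^2+\mu^2\rho^2(\Phi''+\rho\Phi''')\big]\partial_ts+\lambda^2\rho^2|\nabla s|^2+O(\rho^3|\nabla s|^2).$$

By (4.1), the term containing $\partial_ts$ equals $-Z\cdot\nabla(\mu-\lambda)+O(\rho^3|\nabla s|^2)$. We integrate it by parts using (4.3). This produces $(\mu-\lambda)mH_t\xi^2$, with errors $O\big(\rho^3(|\nabla s|^2\xi^2+|\nabla s||\xi||\nabla\xi|)\big)$.

Now $f\rho+\mu m=-m'$. The remaining quadratic terms $\rho^2\big(a(\nabla\xi,\nabla\xi)+\lambda\nabla s\cdot\nabla\xi^2+\lambda^2|\nabla s|^2\xi^2\big)$ equal $\rho^2a(G,G)$, up to errors of the same kind. Therefore
$$Q_{\mathcal T}(\varphi)=\int\rho^2a(G,G)-\int(m'+\lambda m)H_t\xi^2-m(0)\int_SH\psi^2+O\Big(\int\rho^3\big(|\nabla s|^2\xi^2+|\nabla s||\xi||G|\big)\Big).\tag{4.5}$$

We estimate each term. Splitting at $s=s_0$ and using (a),
$$\int\rho^3|\nabla s|^2\xi^2\lesssim(s_0+o(1))\,\mathcal E .$$
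The part of $G$ containing $\chi'$ is supported in $\Lambda\le s\le\Lambda+1$. There $e^{-2\lambda s}\lesssim e^{-\lambda\Lambda/2}|\beta'|$, so its contribution to $\int\rho^2|G|^2$ is at most $Ce^{-\lambda\Lambda/2}\mathcal E$. The part containing $\nabla\vartheta$ is controlled by (b). For the part containing $\nabla\psi$ we use (c), together with the fact that $\rho^2DV(\rho\nu)$ acts on $\nu^\perp$ as multiplication by $m$. Hence
$$\int\rho^2a(G,G)\le\sigma\int_S|\nabla\psi|^2+\epsilon(\mathcal E+\mathcal G),$$
and the last term of (4.5) is at most $\epsilon(\mathcal E+\mathcal G)$. Finally,
$$-\int_0^\infty m'(t)(H+2tK)\,dt-m(0)H=2\sigma K .$$
Using (c) once more, we conclude that
$$0\le\int_S\big(\sigma|\nabla\psi|^2+(2\sigma K-\lambda I)\psi^2\big)+\epsilon(\mathcal E+\mathcal G).\tag{4.6}$$

**Step 5: conclusion.** By (4.4), $\mathcal E\lesssim\mathcal G$ and $\int_SI\psi^2\ge-\epsilon\mathcal G$. So in (4.6) we may replace $\lambda$ by $\lambda_0=\min\{\lambda,\sigma/(4\sigma_1)\}$. Since $2K=H^2-|A|^2$ and $0\le H\le2\delta$,
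$$2\sigma K-\lambda_0I\le-\tfrac34\sigma|A|^2-(\lambda_0-2\delta)\sigma H .$$
Taking $\epsilon$ small gives (4.2) with $c=\lambda_0/2$. ∎

## 5. Area and flatness of the boundary

Fix $\delta$ as in Proposition 4.2. Let $\mathcal B\subset S$ be the closed set formed by the points that are not $\delta$-good, together with the closure of the excluded bounded set.

Let $d_S$ be the intrinsic distance of $S$, and put $\ell=d_S(\cdot,\mathcal B)\in[0,\infty]$. For $Z\subset S$ write $D_r(Z)=\{d_S(\cdot,Z)<r\}$. Multiplying by a cut-off function of $\ell$, we deduce from (4.2) that
$$\int_S(|A|^2+cH)\psi^2\le3\int_S|\nabla\psi|^2+C\int_{\{\ell\le1\}}\psi^2\tag{5.1}$$
for every Lipschitz $\psi$ with compact support.

The first lemma is a version of Pogorelov's argument [Po].

**Lemma 5.1.** *For every finite set $Z\subset S$ and every $r>0$,*
$$|D_r(Z)|\le4\pi r^2\,\#Z+Cr^2\,|D_r(Z)\cap\{\ell\le1\}| .$$

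*Proof.* Let $\tau=d_S(\cdot,Z)$. Up to a null set, $D_r(Z)$ is a disjoint union of geodesic segments that start on $Z$ and realize $\tau$. Along such a segment, of length $r'\le r$, the polar Jacobian satisfies
$$j(0)=0,\qquad j'(0)=1,\qquad j''=-Kj\le\tfrac12|A|^2j .$$
Integrating three times,
$$\int_0^{r'}j\,d\tau\le\frac{r^2}2+\frac14\int_0^{r'}(r-\tau)^2|A|^2j\,d\tau .$$
Hence $|D_r(Z)|\le\pi r^2\#Z+\frac14\int_S|A|^2(r-\tau)_+^2$. Apply (5.1) with $\psi=(r-\tau)_+$, and absorb the resulting term $\frac34|D_r(Z)|$. ∎

**Lemma 5.2.** *There is $M\geq10^4$ such that, if $r\ge1$ and $\ell(y)\ge Mr$, then $|\nu-\nu(y)|\le1/100$ on $D_{100r}(y)$.*

*Proof.* Lemma 5.1 gives $|D_R(y)|\le4\pi R^2$ for $R\le Mr/2$. A logarithmic cut-off in (4.2) then gives
$$\int_{D_{1000r}(y)}(|A|^2+H)\le\varepsilon^2,\qquad\varepsilon^2=C/\log M.\tag{5.2}$$

Fix a small absolute constant $\eta_0\le1/100$. Let $R(x)$ be the largest radius such that $|\nu-\nu(x)|\le\eta_0$ on $D_{R(x)}(x)$. It is bounded below by Proposition 3.1. Suppose that $R(y)<100r$. By point selection there is $x_0\in D_{400r}(y)$ such that $R:=R(x_0)<100r$ and $R(x)\ge R/2$ for all $x\in D_{2R}(x_0)$.

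Around each such $x$, the surface contains the graph of a function $w$ over a disc of radius $R/4$, with $|\nabla w|\le2\eta_0$. This function solves
$$\alpha_{ij}w_{ij}=h,\qquad|\alpha_{ij}-\delta_{ij}|\lesssim\eta_0^2,\qquad|h|\lesssim H .$$
By (5.2) and the boundedness of $H$, we have $\|D^2w\|_2\lesssim\varepsilon$ and $\|h\|_p\lesssim\varepsilon^{2/p}$ for $p\ge1$.

Extend $\alpha_{ij}$ by $\delta_{ij}$ and $h$ by $0$ outside the disc. Since $\eta_0$ is small, the Calderón–Zygmund inequality and a Neumann series give a solution $w_1$ of $\alpha_{ij}(w_1)_{ij}=h$ in $\mathbb R^2$. It is the Newtonian potential of a function $h_1$ supported in the disc, with $\|h_1\|_p\lesssim\|h\|_p$ for $p=\frac32,2,3$. Therefore
$$\|\nabla w_1\|_\infty\lesssim\big(\|h_1\|_{3/2}\|h_1\|_3\big)^{1/2}\lesssim\varepsilon,\qquad\|D^2w_1\|_2\lesssim\varepsilon .$$

The difference $w-w_1$ solves the homogeneous equation. The interior $W^{2,3}$ estimate and Morrey's inequality bound the oscillation of its gradient on the disc of radius $R/8$ by $C\|D^2(w-w_1)\|_2\lesssim\varepsilon$. This bound is invariant under scaling.

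Chaining along geodesics, we get $|\nu-\nu(x_0)|\lesssim\varepsilon$ on $D_{2R}(x_0)$. For large $M$ this contradicts the definition of $R(x_0)$. ∎

**Lemma 5.3.** *For $b\in S$ and $r\ge1$, the set of points $y\in S$ with $d_\Omega(y,b)<r$ and $\ell(y)\ge Mr$ has area at most $Cr^2$.*

*Proof.* Cover the unit sphere by finitely many caps of radius $1/100$. By Lemma 5.1, it suffices to show that two such points $y_1,y_2$, with normals in the same cap, satisfy $d_S(y_1,y_2)<200r$.

Suppose not, and regard the centre $e$ of the cap as the upward direction. By Lemma 5.2, the disjoint balls $D_{100r}(y_i)$ contain graphs $\Gamma_i\ni y_i$ over the disc of radius $10r$ in $e^\perp$ centred at the projection of $b$. Say $\Gamma_1$ lies below $\Gamma_2$.

There is a path in $\overline\Omega$ from $y_1$ to $y_2$ that stays within distance $r$ of $b$. It must reach $\Gamma_2$ from below. But $\nu$ points upward on $\Gamma_2$, so the points just below $\Gamma_2$ lie outside $\overline\Omega$. This is a contradiction. ∎

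## 6. Proof of the main results

Let $\mathcal N\subset\mathcal B$ be a maximal $1$-separated set for $d_S$, and put $\mathfrak n(k)=\#(\mathcal N\cap B_k)$. By (2.1) and Proposition 3.1, every Euclidean ball of radius $r\ge1$ contains at most $Cr^3$ points of $\mathcal N$. The balls $D_2(b)$, $b\in\mathcal N$, have bounded area and cover $\{\ell\le1\}$.

**Proposition 6.1.** *Let $n=3$ and let $\kappa$ be critical. Then $\mathcal N$ is finite. If $u$ is stable, then $\mathcal N$ is empty.*

*Proof.* Fix $k$ with $\mathfrak n(k)>0$, and let $\tau=d_\Omega(\cdot,\mathcal N\cap B_k)$. Constants below do not depend on $k$, $r$ or $R$. We claim that, for $r\ge1$,
$$|S\cap\{\tau<r\}|\lesssim r^2\,\mathfrak n(k+Cr).\tag{6.1}$$
By Lemma 5.3, the points with $\ell\ge Mr$ contribute at most $Cr^2\mathfrak n(k)$. The other points lie in $D_{(M+1)r}(Z)$, where $Z=\mathcal N\cap B_{k+(M+2)r}$. Lemma 5.1 bounds the area of this set by $Cr^2\mathfrak n(k+Cr)$. This proves (6.1).

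If $\tau(x)<r$, then any nearest point of $S$ to $x$ satisfies $\tau<2r$. The Jacobian of $(y,t)\mapsto y+t\nu(y)$ is at most $(1+Ct)^2$. So Lemma 3.2 and (6.1) give
$$\int_{\{\tau<r\}}q^2\lesssim r^2\,\mathfrak n(k+Cr).\tag{6.2}$$

Take $R_0$ from Lemma 4.1 and $R>2R_0$. We apply Lemma 2.1 with $\omega=0$ and
$$\zeta=\zeta_0\,\min\Big\{1,\ \frac{\log_+(R/\tau)}{\log(R/R_0)}\Big\}.$$
Apart from a fixed finite number of exceptions, each point of $\mathcal N\cap B_k$ contributes at least $c_\delta$ to the left-hand side, by Lemma 4.1. There are no exceptions if $u$ is stable. The corresponding balls have bounded overlap. Summing (6.2) over dyadic radii to estimate the right-hand side, we obtain
$$\mathfrak n(k)\le\frac{C}{\log(R/R_0)}\,\mathfrak n(k+CR)+C_* .$$

Fix $R$ so large that the coefficient is at most $\frac12$. Iterating,
$$\mathfrak n(k)\le2^{-j}\,\mathfrak n(k+jCR)+2C_* .$$
Since $\mathfrak n$ grows at most cubically, letting $j\to\infty$ gives $\mathfrak n(k)\le2C_*$. ∎

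**Proof of Theorem 1.1.** By Theorem 1.2, $\kappa$ is critical. By Proposition 6.1, $\mathcal B$ is empty, so $\ell\equiv\infty$. Then (5.2) holds for arbitrarily large $M$ and $r$, and hence $A\equiv0$. By Theorem A, $\Omega$ is a half-space and $u$ is parallel. ∎

**Proof of Theorem 1.3.** We may assume that $\Omega$ is not a half-space, so that $H>0$ by Theorem A. A component of $S$ disjoint from $\mathcal B$ would be flat, by (5.2). So every component meets the finite set $\mathcal N$.

The set $\{\ell\le1\}$ has finite area, and Lemma 5.1 gives $|D_r(\mathcal N)|\lesssim r^2$. Insert $\psi=(1-d_S(\cdot,\mathcal N)/r)_+$ in (5.1) and let $r\to\infty$. This gives $\int_S(|A|^2+H)<\infty$.

In particular $\int_S|K|<\infty$. By Huber's theorem [Hu], a complete orientable surface with this property is conformally a compact surface with finitely many punctures. ∎

**Proof of Corollary 1.4.** As observed in [LS], the comparison principle of Finn and Hwang [FH] for unbounded domains gives $0<u<c_h$. Since $f'=-b<0$, the gradient is bounded by [LS, Theorem 1.5]. Condition (1.3) holds with $L=c_h$, so Theorems 1.1–1.3 apply. ∎
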